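# Exact tensor completion in polynomial time at the information-theoretic threshold

Claude

*Autonomous unpublished manuscript*

## Abstract

A bounded-rank tensor of order $k\ge3$ and side $n$ has $O(n)$ parameters. For rank at least two, however, the known polynomial-time completion algorithms need about $n^{k/2}$ uniformly random entries, even for Gaussian factors. We show that this gap disappears for noiseless completion of random or smoothed real tensors.

For every fixed order and every fixed CP rank $r$, a polynomial-time algorithm recovers the tensor as soon as every slice contains $r$ observed entries. This happens after $n\log n+(r-1)n\log\log n+O(n)$ samples. One sample earlier, there are infinitely many completions.

We also show that $O(n)$ samples suffice to recover 99% of the entries to arbitrary precision, and that $O(n\log n)$ one-bit measurements with known thresholds suffice for any fixed mean squared error. The algorithms first find the absolute values of the factors and then find their signs by linear algebra over $\mathbb F_2$.

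## 1. Introduction

Fix $k\ge3$ and $r\ge1$. Let $V=V_1\sqcup\dots\sqcup V_k$, with $|V_j|=n$. We call the elements of $V$ *vertices*. The positions of an order-$k$ tensor are the *edges* $e\in\mathcal E=V_1\times\dots\times V_k$, viewed as $k$-sets. The edges through one vertex form a *slice*.

A *configuration* $a=(a_v)_{v\in V}$ consists of the rows $a_v\in\mathbb R^r$ of $k$ factor matrices. It defines a tensor of CP rank at most $r$:
$$T^a_e=\sum_{l=1}^r\prod_{v\in e}a_{v,l}.$$
We observe $T=T^a$ at $m$ independent uniform edges and wish to recover it.

### Previous results

**Without a bound on running time.** Ghadermarzy, Plan and Yılmaz [1, 2] showed that $O(n)$ samples give small mean squared error, even when each sample is one bit. No polynomial-time implementation of their estimators is known. Hamaguchi and Tanigawa [3] proved that $n\log n+(r+o(1))n\log\log n$ entries determine a generic tensor. They note that "no polynomial-time algorithm is known for recovering low-rank tensors with $O(n\log n)$ samples, even experimentally."

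**In polynomial time.** Under incoherence-type assumptions, the best bounds are $n^{k/2}\operatorname{polylog}n$. See Jain–Oh [4], Barak–Moitra [5], Potechin–Steurer [6] and Liu–Moitra [7] for $k=3$, and Montanari–Sun [8] for general $k$. Stephan and Zhu [9] removed the logarithms for weak recovery. Barak and Moitra gave evidence, based on refuting random constraint satisfaction problems, that the exponent is optimal for noisy completion.

Nearly linear bounds were known in three other settings:

- rank one, by Gaussian elimination [9, 10];
- with side information, namely vectors correlated with all the factors (Yu–Xi [11]);
- under adaptive or structured sampling (see Luo, Ma, Stephan and Zhu [12]).

The 2026 paper [12] summarizes the situation: "for tensors of rank greater than one, all existing results under uniform sampling support the conjectured statistical-to-computational gap." To my knowledge, no exponent below $3/2$ was known even for $k=3$, $r=2$ and standard Gaussian factors.

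### New results

Let $K\ge2$. Call $a$ **$K$-smooth** if its rows are independent, each row has a density bounded by $K$, and $\mathbb E\|a_v\|^{12}\le K$. The rows may have different distributions, and the algorithms know only $K$. Gaussian factors qualify. So do arbitrary bounded factors after a small Gaussian perturbation.

The algorithms receive $\tau>0$ and rational observations $y_e$ with $|y_e-T_e|\le\tau$. The errors may be adversarial. Running time is measured in bit operations. "With high probability" (w.h.p.) means with probability $1-o(1)$ over $a$ and the sample.

Let $m_*$ be the first time at which every slice contains $r$ observed entries. By the Erdős–Rényi coupon collector theorem [13],
$$m_*=n\log n+(r-1)n\log\log n+O_{\mathbb P}(n).$$

**Theorem 1 (the exact threshold).** Fix $k,r,K$, and let $a$ be $K$-smooth. There are a constant $C=C(k,r)$ and an algorithm such that the following hold w.h.p.

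1. For every $m<m_*$, infinitely many tensors of rank at most $r$ agree with $T$ on the first $m$ samples.
2. $T$ is the only real tensor of rank at most $r$ that agrees with $T$ on the first $m_*$ samples.
3. For every $\tau\le n^{-C\log n}$, given the first $m_*$ observations, the algorithm runs in time $\operatorname{poly}(n,\log(1/\tau))$ and returns a configuration $b$ with $\|T^b-T\|_\infty\le n^{C\log n}\tau$.

Thus every entry is recovered to any desired precision, with a loss of $O(\log^2n)$ bits.

**Theorem 2 (linearly many samples).** There are $C=C(k,r)$ and an algorithm with the following property. Let $a$ be $K$-smooth, let $0<\varepsilon<1$, and suppose $(K/\varepsilon)^C\le n^{1/4}$ and $\tau\le n^{-C\log n}$. Given $m\ge(K/\varepsilon)^Cn$ observations, the algorithm runs in time $\operatorname{poly}(n,\log(1/\tau))$. W.h.p. it returns $b$ such that
$$|T^b_e-T_e|\le n^{C\log n}\tau$$
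for all but an $\varepsilon$ fraction of $e\in\mathcal E$.

The order $n$ is optimal, since fewer than $n/2$ samples leave half of the slices unobserved.

In Theorem 2, $K$ may grow with $n$. Take arbitrary factors with entries in $[-1,1]$ and add independent $N(0,\kappa^2)$ perturbations, where $\kappa\le1$. Then $K=O(\kappa^{-r})$. For small $c>0$, a perturbation of size $n^{-c}$ therefore allows $n^{1+O(c)}$ samples.

High-precision data are not needed to pass below $n^{k/2}$.

**Theorem 3 (one-bit measurements).** Fix $k,r,K,\varepsilon$. Suppose the rows are independent, with densities supported on $[-1,1]^r$ and lying between $1/K$ and $K$ there. We observe $(e_i,\theta_i,y_i)$, where the thresholds $\theta_i$ are independent and uniform on $[-r,r]$, and
$$y_i=\operatorname{sign}(T_{e_i}+\xi_i-\theta_i).$$
There are constants $C_0,\tau_0>0$ and a polynomial-time algorithm with the following property. If $m\ge C_0n\log n$ and the errors $|\xi_i|\le\tau_0$ are arbitrary, then w.h.p. it returns $b$ with $n^{-k}\|T^b-T\|_F^2\le\varepsilon$.

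These results do not refute the Barak–Moitra conjecture for general noisy completion. Section 9 explains the distinction.

### The idea

Averaging $T$ over all but two modes gives a matrix, which can be estimated from $O(n)$ samples. This is the approach of [11], but for centered factors the average nearly vanishes. We average the *squared* entries instead. This reveals the magnitudes $|a_{v,l}|$ approximately.

Once the magnitudes are known, an observation has the form $\sum_l\pm w_l$ with known weights $w_l$. Generic weights have distinct signed sums. Hence one observation reveals all $r$ parities $\prod_{v\in e}\operatorname{sign}(a_{v,l})$, and we obtain $r$ linear systems over $\mathbb F_2$.

The difficulty is that Gaussian elimination needs every equation to be correct, while with $O(n)$ samples a constant fraction of the magnitude estimates are wrong. We first refine most magnitudes to high precision without knowing the signs of the factors. We then extract a large subhypergraph that contains no wrong equation.

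## 2. Preliminaries

The constants $C,c>0$ depend only on $k,r$ and may change from line to line. Write $X\lesssim Y$ for $X\le K^CY$. The product $\circ$, absolute values and signs of vectors are taken coordinatewise. For a set $f$ of vertices, $a_f$ is the coordinatewise product of the $a_v$, $v\in f$. Standard basis vectors are written $\mathbf e_l$.

Put
$$q=r2^r,\quad \gamma=\frac1{2400k},\quad c_0=\min\Big(\frac{\gamma}{\mathrm e^2},\frac1{10q}\Big),\quad c_1=\frac{c_0}{20kr^k},\quad c_2=\frac{c_1}{10kr}.$$
We use the parameters
$$L=K^{C_1},\qquad \eta=(\varepsilon/K)^{C_2},\qquad D=\lceil\eta^{-100}\rceil.$$
We choose $C_1$ first. The exponents hidden in $\lesssim$ do not depend on $C_2$, which we choose large relative to all of them. The constants in the theorems are chosen last.

Let $\Omega$ be the first $Dn$ sampled edges. W.h.p. they are distinct, since $(Dn)^2/n^k=o(1)$.

Two configurations are *equivalent* if $b'_{v,l}=\lambda_{j,l}b_{v,\pi(l)}$ for $v\in V_j$, where $\pi$ is a permutation and $\prod_j\lambda_{j,l}=1$. Equivalent configurations define the same tensor.

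For a nonnegative configuration $x$ and a vector $w\in\mathbb R^r$, define
$$\rho_e(x)=\min_{\sigma\in\{\pm1\}^r}|y_e-\langle\sigma,x_e\rangle|,\qquad \operatorname{gap}(w)=\min_{\sigma\ne\sigma'\in\{\pm1\}^r}|\langle\sigma-\sigma',w\rangle|.$$
The residual $\rho_e$ is invariant under equivalence, and $\operatorname{gap}(w)=\operatorname{gap}(|w|)$.

A *$j$-link* is an edge with its vertex in $V_j$ removed. A *block* is a list of $q$ such links $f_1,\dots,f_q$, for the same $j$. A block is *$\Lambda$-good* if both of the following hold:

- $\|a_u\|\le\Lambda$ for all its vertices $u$;
- any $r$ of the vectors $a_{f_1},\dots,a_{f_q}$ form a matrix whose inverse has norm at most $\Lambda$.

### The factors

**Lemma 4.** W.h.p. the following hold.

**(P1)**

- (i) At most $c_2n/2$ vertices have a coordinate with $|a_{v,l}|\notin[1/L,L]$.
- (ii) We have $\operatorname{gap}(a_e)\ge2/L$ for all but a $c_2$ fraction of $\mathcal E$.
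- (iii) Choose $r$ independent uniform vertices in each $V_j$. With probability at least $0.9$, the $k$ matrices formed by their rows, and their inverses, all have norm at most $L$.
- (iv) For each $j$, a block of independent uniform $j$-links is $L$-good with probability at least $0.9$.

**(P2)** All $\|a_v\|\le n^C$ and all $\operatorname{gap}(a_e)\ge n^{-C}$. For any $r$ distinct $j$-links $f_i$, the matrix with rows $a_{f_i}$ has an inverse of norm at most $n^C$.

**(P3)** Let $Q_j$ have rows $(a_{v,l}a_{v,l'})_{l\le l'}$, for $v\in V_j$. Then
$$Q_j^\top Q_j/n\succeq K^{-C}I,\qquad \frac1n\sum_{v\in V_j}a_{v,l}^2\ge K^{-C},\qquad \frac1n\sum_{v\in V_j}\|a_v\|^6\lesssim1.$$

*Proof.* Let $P$ be a polynomial of degree at most $p=O(1)$ in at most $p$ rows, with a coefficient of absolute value at least one. By the polynomial sublevel-set inequality [14], the set $\{|P|\le t\}$ occupies at most a $Ct^{1/p}$ fraction of $[-R,R]^{pr}$, for $R\ge1$. Thus
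$$\mathbb P(|P(a)|\le t)\le pK/R+CK^pR^{pr}t^{1/p}.$$
Taking $R=t^{-1/(2p^2r)}$ gives
$$\mathbb P(|P(a)|\le t)\lesssim t^c\qquad(0<t\le1).\tag{1}$$

This applies to $a_{v,l}$, to $\langle\sigma-\sigma',a_e\rangle$, and to $\det(a_{f_i,l})_{i,l}$ for distinct links $f_1,\dots,f_r$. The determinant has integer coefficients. It is nonzero because the substitution $a_{u,l}=\mathbf 1[u\in f_l]$ gives the identity matrix. Now (P2) follows from (1), the moment bound, Cramer's rule and a union bound.

For large $C_1$, the same estimates make the expectation of each failure fraction in (P1) as small a constant as we wish. Repeated vertices contribute $O(1/n)$. Changing one row changes each fraction by $O(1/n)$, so McDiarmid's inequality gives (P1).

Finally, (1) gives $\mathbb Ea_{v,l}^2\ge K^{-C}$. It also gives $\mathbb EP(a_v)^2\ge K^{-C}$ for every quadratic form $P$ with unit coefficient vector. All the empirical averages in (P3), including the entries of $Q_j^\top Q_j/n$, have variance at most $K/n$. Chebyshev's inequality finishes the proof. ∎

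From now on we fix such an $a$.

### The sample

An edge *meets $S$ twice* if it contains at least two vertices of $S$. For a vertex $v$ of degree at least $0.9D$ in $\Omega$, take its first $qN$ edges, where $N=\lfloor D/(2q)\rfloor$. Remove $v$ from these edges and group them in order into $N$ blocks.

**Lemma 5.** W.h.p. the following hold.

**(S1)** Each of the following sets has densities in $\Omega$ and in $\mathcal E$ that differ by at most $\eta$:
$$\{e:|T^b_e-T_e|\le t\},\quad \{e:e\cap B\ne\emptyset\},\quad \Big\{e:\prod_{v\in e}\zeta_v=1\Big\},\quad\{e:\operatorname{gap}(a_e)<2/L\}.$$
This holds simultaneously for all $b$, $t$, $B\subseteq V$ and $\zeta\in\{\pm1\}^V$.

**(S2)** Every $S\subseteq V$ with $|S|\le c_0n$ is met twice by at most $\gamma D|S|$ edges of $\Omega$.

**(S3)** For every $B\subseteq V$ with $|B|\le c_0n$, all but $\eta n$ vertices have degree at least $0.9D$ and have more than $N/2$ blocks that are $L$-good and disjoint from $B$.

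*Proof.* **(S1)** Membership of $p$ given edges in a set of the first type is determined by the signs of $2p$ polynomials of degree at most $k$ in $krn+1$ variables. For $p>krn$, Warren's theorem [15] bounds the number of sign patterns by $(Cp/n)^{krn+1}$. There are only $2^{O(n)}$ sets of the other types. The whole family therefore has VC dimension $O(n)$. The VC inequality bounds the uniform deviation by $C/\sqrt D\le\eta$ w.h.p.

**(S2)** A random edge meets a fixed $s$-set twice with probability at most $(s/n)^2$. Put $\vartheta=\mathrm es/(\gamma n)\le1/\mathrm e$. The probability that some $s$-set fails is at most
$$\Big(\frac{\mathrm ekn}s\Big)^s\vartheta^{\gamma Ds}=\Big(\frac{\mathrm e^2k}{\gamma}\vartheta^{\gamma D-1}\Big)^s\le\vartheta^s.$$
The sum over $1\le s\le c_0n$ is $o(1)$. This argument works for any $D$ above a constant.

**(S3)** Fix $j$. By Chernoff's bound, a given set of $s=\lceil\eta n/(2k)\rceil$ vertices of $V_j$ has total degree below $0.9Ds$ with probability at most $\exp(-cD\eta n)$. A union bound over at most $2^n$ sets handles the degrees.

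Next fix $B$ and condition on the $j$th coordinates of all samples. The blocks of the vertices in $V_j$ are then independent. Each is $L$-good and avoids $B$ with probability at least $0.9-qc_0\ge0.8$. So the vertices of sufficient degree fail independently, each with probability at most $\exp(-cD)$. At least $s$ of them fail with probability at most $2^n\exp(-cD\eta n)$. Take a union bound over $j$ and the at most $2^{kn}$ sets $B$. ∎

## 3. Two stability lemmas

The first lemma says that one block determines the magnitudes at a vertex, without knowledge of any signs.

**Lemma 6.** Let $e_i=\{v\}\cup f_i$, for $1\le i\le q$, be observed edges whose links form a $\Lambda$-good block, where $\Lambda\ge2$. Let $x\ge0$ satisfy $\|x_u-|a_u|\|\le s\le\Lambda^{-C}$ for all $u\in\bigcup_i f_i$. Put $\rho=\max_i\rho_{e_i}(x)$. Then
$$\|x_v-|a_v|\|\le\Lambda^C(\rho+\tau+s\|a_v\|).$$
Conversely, if $x_v=|a_v|$, then $\rho\le\tau+\Lambda^Cs\|a_v\|$.

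*Proof.* We have $\|x_{f_i}-|a_{f_i}|\|\le\Lambda^Cs$, which gives the converse. It also shows that for each $i$ there is a sign vector $\sigma_i$ with
$$|\langle\sigma_i\circ x_v-a_v,\,a_{f_i}\rangle|\le\rho+\tau+\Lambda^Cs\|x_v\|.$$
Since $q=r2^r$, some $r$ indices share one sign vector $\sigma$. The block is good, so $h=\sigma\circ x_v-a_v$ satisfies
$$\|h\|\le\Lambda^C(\rho+\tau+s\|a_v\|+s\|h\|).$$
Absorb the last term into the left side, and use $\|x_v-|a_v|\|\le\|h\|$. ∎

The second lemma says that agreement on most entries forces agreement on most rows. It assumes no bound on $b$.

**Lemma 7.** Suppose $|T^b_e-T_e|\le s$ on all but a $c_1$ fraction of $\mathcal E$, where $0\le s\le K^{-C}$. Then some $b'$ equivalent to $b$ satisfies $\|b'_v-a_v\|\lesssim s$ for all but $c_0n$ vertices.

*Proof.* Call an edge *close* if it satisfies the assumed inequality. Choose a list $I_j$ of $r$ independent uniform vertices in each $V_j$. Call $v\in V_j$ *anchored* if all edges in $\{v\}\times\prod_{i\ne j}I_i$ are close.

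The expected number of unanchored vertices is at most $kr^{k-1}c_1n\le c_0n/20$. By Markov's inequality and (P1)(iii), we can choose the lists so that:

- at most $c_0n/2$ vertices are unanchored;
- all edges in $\prod_jI_j$ are close;
- the matrices $A_j$ with rows $(a_u)_{u\in I_j}$ satisfy $\|A_j\|,\|A_j^{-1}\|\le L$.

Let $B_j$ be the corresponding matrices for $b$, and put $G_j=A_j^{-1}B_j$. Applying $A_j^{-1}$ in each mode gives
$$\sum_l\bigotimes_jG_j\mathbf e_l=\sum_l\mathbf e_l^{\otimes k}+O(s'),\qquad s'\lesssim s.\tag{2}$$

We use Jennrich's simultaneous diagonalization argument. Contract mode 3 with a vector $w$, and all later modes with the all-ones vector $\mathbf 1$. The result is
$$J(w)=G_1\Sigma(w)G_2^\top=\operatorname{diag}(w)+O(s'\|w\|),$$
where $\Sigma(w)$ is diagonal. In particular $J(\mathbf 1)$ is invertible, and hence so are its three factors. For $w=(1,\dots,r)$, the matrix
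$$J(w)J(\mathbf 1)^{-1}=\operatorname{diag}(1,\dots,r)+O(s')$$
has the columns of $G_1$ as an eigenbasis. Its eigenvalues are simple and separated. After an equivalence, we therefore have $G_1=I+O(s')$.

Apply $G_1^{-1}$ to the first mode of (2). This gives $\bigotimes_{j\ge2}G_j\mathbf e_l=\mathbf e_l^{\otimes(k-1)}+O(s')$ for each $l$. Rescale so that $(G_j)_{ll}=1$ for $2\le j<k$, absorbing the factors in mode $k$. Reading the entries with at most one index different from $l$ shows that $G_j=I+O(s')$ for every $j$.

Now let $v\in V_j$ be anchored, with $\|a_v\|_\infty\le L$. Apply the matrices $A_i^{-1}$ to its $r^{k-1}$ close entries:
$$\sum_lb'_{v,l}\bigotimes_{i\ne j}G_i\mathbf e_l=\sum_la_{v,l}\mathbf e_l^{\otimes(k-1)}+O(K^Cs).$$
The diagonal entries give $(I+O(s'))b'_v=a_v+O(K^Cs)$, so $\|b'_v-a_v\|\lesssim s$. By (P1)(i), at most $c_0n$ vertices have been excluded. ∎

## 4. Approximate magnitudes from squared entries

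Let $M_{uv}$, for $u\in V_1$ and $v\in V_2$, be the average of $T_e^2$ over the edges containing $u$ and $v$. Then
$$M_{uv}=\sum_{l,l'}\Gamma_{ll'}\,a_{u,l}a_{u,l'}\,a_{v,l}a_{v,l'},\qquad \Gamma_{ll'}=\prod_{j\ge3}\frac1n\sum_{w\in V_j}a_{w,l}a_{w,l'}.$$
Thus $M=Q_1\Gamma'Q_2^\top$, where $\Gamma'$ is diagonal with entries $\Gamma_{ll}$ and $2\Gamma_{ll'}$. In particular $\operatorname{rank}M\le R:=r(r+1)/2$.

Put
$$\alpha_l=(a_{u,l}^2)_{u\in V_1},\qquad g_l=\Gamma_{ll}^{-1}Q_2(Q_2^\top Q_2/n)^{-1}\mathbf e_{(l,l)}.$$
By (P3),
$$Mg_l/n=\alpha_l,\qquad \|g_l\|\lesssim\sqrt n,\qquad\|\alpha_l\|\lesssim\sqrt n.\tag{3}$$
No lower bound on the off-diagonal $\Gamma_{ll'}$ is needed.

**Lemma 8.** Let $\Theta\ge K^C$ and $m\ge\Theta^{14}n$. Let $(e_i,Z_i^0)_{i\le m}$ be i.i.d., with $e_i$ uniform, $|Z_i^0|\le\Theta$, and
$$\mathbb E_e\big(\mathbb E[Z^0\mid e]-T_e^2\big)^2\lesssim1/\Theta.$$
Suppose we are given the $e_i$ and numbers $Z_i$ with $m^{-1}\sum_i|Z_i-Z_i^0|\le\Theta^{-6}$. Then w.h.p. we can compute, in time polynomial in the input length and $\Theta$:

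- a matrix $\widehat M$ with $\|\widehat M-M\|_F\lesssim n\Theta^{-1/2}$;
- a list of $\Theta^C$ vectors that contains, for each $l$, a vector $h$ with $\|h-\alpha_l\|\lesssim\sqrt{n/\Theta}$.

*Proof.* We use max-norm matrix estimation, as in [16]. The norm $\|Y\|_{\max}$ is the minimum of $\|A\|_{2,\infty}\|B\|_{2,\infty}$ over factorizations $Y=AB^\top$. Grothendieck's inequality gives $|\langle E,Y\rangle|\le2\|E\|_{\infty\to1}\|Y\|_{\max}$.

Let $u_i,v_i$ be the first two vertices of $e_i$, and put
$$X=\frac{n^2}m\sum_iZ_i\,\mathbf e_{u_i}\mathbf e_{v_i}^\top.$$
Let $\bar X$ be the expectation of the same sum with $Z_i^0$ in place of $Z_i$. Jensen's inequality gives $\|\bar X-M\|_F^2\lesssim n^2/\Theta$. Hoeffding's inequality and a union bound over $4^n$ pairs of sign vectors give, w.h.p.,
$$\|X-\bar X\|_{\infty\to1}\le4\Theta n^2\sqrt{n/m}+n^2\Theta^{-6}\le5n^2\Theta^{-6}.$$

Obtain $M^\circ$ from $M$ by zeroing the rows and columns of vertices with $\|a_v\|>\Theta$. The factorization of $M$ gives $\|M^\circ\|_{\max}\le K^C\Theta^4\le\Theta^5$. Since $|M_{uv}|\lesssim\|a_u\|^2\|a_v\|^2$, (P3) gives $\|M-M^\circ\|_F^2\lesssim n^2/\Theta^2$.

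By semidefinite programming, find $\widehat M$ minimizing $\|Y-X\|_F^2$ over $\|Y\|_{\max}\le\Theta^5$, up to additive error one. Comparison with $M^\circ$ yields
$$\|\widehat M-\bar X\|_F^2\le\|M^\circ-\bar X\|_F^2+2\langle X-\bar X,\widehat M-M^\circ\rangle+1\lesssim n^2/\Theta+1.$$
In our applications $\Theta\le n$; otherwise solve to additive error $n^2/\Theta$. This proves the first claim.

Let $P$ project onto the top $R$ left singular vectors of $\widehat M$. Then $\|(I-P)M\|\le2\|\widehat M-M\|$. By (3), $\|(I-P)\alpha_l\|\lesssim\sqrt{n/\Theta}$. Take a net of spacing $\sqrt{n/\Theta}$ in the ball of radius $K^C\sqrt n$ in the range of $P$. ∎

Call a nonnegative configuration $x$ **$t$-accurate** if, after an equivalence with positive scalings,
$$\|x_v-|a_v|\|\le t(1+\|a_v\|)\tag{4}$$
for all but $\eta n$ vertices.

**Corollary 9.** W.h.p. we can compute from $\Omega$ a list of $\eta^{-C}$ configurations, one of which is $\eta$-accurate.

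*Proof.* Take $\Theta=\eta^{-7}$, $Z_i=\min(y_{e_i}^2,\Theta)$ and $Z_i^0=\min(T_{e_i}^2,\Theta)$. The mean squared bias is at most $\mathbb E_eT_e^6/\Theta\lesssim1/\Theta$, by (P3). Also $|Z_i-Z_i^0|\le2\sqrt\Theta\,\tau\le\Theta^{-6}$.

Apply Lemma 8 with each mode in the role of $V_1$. Enumerate all choices of one list vector $h$ for each pair $(j,l)$, and set $x_{v,l}=\sqrt{\max(h_v,0)}$, computed to accuracy $\eta/(2r)$.

We have $\big|\sqrt{\max(h_v,0)}-|a_{v,l}|\big|^2\le|h_v-a_{v,l}^2|$. For the correct choices, Markov's inequality shows that at most $K^C\eta^3n\le\eta n$ vertices have a coordinate error above $\eta/r$. ∎

## 5. Refining the magnitudes

**Proposition 10.** Suppose $\tau/\eta\le t\le\eta$. Given $t$ and a $t$-accurate configuration, we can compute a $(t/2)$-accurate configuration in polynomial time, using only the observations on $\Omega$.

The proof is deterministic given Lemmas 4 and 5, so the same sample can be reused in every round. A linear program first improves the precision, but may enlarge the exceptional set. A repair step then shrinks that set again.

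*Proof.* Steps 1–3 commute with equivalence, and the analysis allows any choice of minimizers. So we may assume that (4) holds for $x$ itself. Call the vertices satisfying (4) *accurate*.

**Step 1: trimming.** For each $j,l$, discard the $\lceil c_2n\rceil$ vertices of $V_j$ with the largest $x_{v,l}$, and the same number with the smallest. Let $V'$ be the remaining set. Then $|V\setminus V'|\le3krc_2n$.

By (P1)(i) and (4), fewer than $c_2n$ vertices have a coordinate of $x$ outside $[1/(2L),2L]$. So all coordinates of $x$ on $V'$ lie in this interval.

It follows that there is a known $H\lesssim1$ with two properties. First, for each accurate $v\in V'$,
$$|a_v|=x_v\circ(\mathbf 1+\Delta_v^*),\qquad\|\Delta_v^*\|_\infty\le Ht.$$
Second, every observed edge consisting of such vertices satisfies
$$\|x_e-|a_e|\|_1\le Ht,\qquad|y_e-\langle\operatorname{sign}a_e,x_e\rangle|\le Ht.\tag{5}$$
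Set $\Delta_v^*=0$ at all other vertices.

**Step 2: a linear program.** Let $\Omega'$ consist of the edges of $\Omega$ inside $V'$ with $\operatorname{gap}(x_e)\ge1/L$ and $\rho_e(x)\le Ht$. Since $2Ht<1/L$, each such edge has a unique sign vector $\sigma_e$ with residual at most $Ht$. If all its vertices are accurate, then $\sigma_e=\operatorname{sign}a_e$ by (5).

Minimize
$$F(\Delta)=\frac1{Dn}\sum_{e\in\Omega'}\Big|y_e-\Big\langle\sigma_e\circ x_e,\ \mathbf 1+\sum_{v\in e}\Delta_v\Big\rangle\Big|\qquad\text{subject to }\|\Delta\|_\infty\le Ht.$$

At $\Delta^*$, an edge with only accurate vertices contributes a term $\lesssim\tau+t^2$. Every other term is $\lesssim t$, and by (S1) there are at most $2\eta Dn$ such terms. Thus a minimizer $\Delta$ has $F(\Delta)\lesssim\eta t$. By Markov's inequality, all but $c_2Dn$ of its terms are $\lesssim\eta t$.

Put $x'_v=x_v\circ(\mathbf 1+\Delta_v)$. For the analysis only, put $b_v=\operatorname{sign}(a_v)\circ x'_v$. Exclude from $\Omega$ the edges that

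- meet $V\setminus V'$ or an inaccurate vertex;
- have $\operatorname{gap}(a_e)<2/L$; or
- give one of the $c_2Dn$ exceptional terms.

By (P1)(ii) and (S1), the excluded fraction is at most $(3kr+2)c_2+O(\eta)$. By (5), each remaining edge belongs to $\Omega'$ and has $\sigma_e=\operatorname{sign}a_e$. Its linearization error is $\lesssim t^2$, so $|T^b_e-T_e|\lesssim\eta t$.

By (S1), this last bound holds on all but a $c_1$ fraction of $\mathcal E$. Apply Lemma 7 and take absolute values. After a further equivalence,
$$\|x'_v-|a_v|\|\le s\lesssim\eta t\qquad(v\notin B),$$
for some set $B$ with $|B|\le c_0n$.

**Step 3: repair.** Consider each vertex $v$ of degree at least $0.9D$. For each of its $N$ blocks, minimize the largest residual $\rho_e$ among the block's $q$ edges. The variable is the nonnegative row at $v$; all other rows are held at $x'$. This amounts to $2^{rq}$ linear programs of constant size.

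Let $x''_v$ be the coordinatewise median of the $N$ minimizers. Put $x''_v=0$ at vertices of smaller degree.

Suppose a block is $L$-good and avoids $B$. The second part of Lemma 6 bounds its optimal value by $K^C(\tau+s\|a_v\|)$. The first part then places every minimizer within $K^C(\tau+s\|a_v\|)$ of $|a_v|$. By (S3), such blocks form a majority at all but $\eta n$ vertices. At these vertices,
$$\|x''_v-|a_v|\|\lesssim\eta t(1+\|a_v\|).\tag{6}$$

**Step 4: rounding.** Rescale so that, for $j<k$, every column of $x''$ on $V_j$ has median one. In the representative satisfying (6), these medians lie in $[1/(2L),2L]$. So the scalings between the two representatives, and their inverses, are $\lesssim1$.

Cap all coordinates at a sufficiently large $n^C$ and round them to multiples of $\tau$. By (P2), the cap does not affect the vertices satisfying (6). Rounding adds an error $\lesssim\tau\le\eta t$. Hence (6) still holds, and the result is $(t/2)$-accurate. ∎

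Start from an $\eta$-accurate configuration and iterate. After $O(\log(1/\tau))$ rounds we obtain a $t$-accurate configuration with $t\le\tau/\eta\le n\tau$. We may take $\tau$ to be a power of two, so Step 4 keeps the stored coordinates to $O(\log(n/\tau))$ bits.

## 6. Recovering the signs: proof of Theorem 2

Let $x$ be the configuration just obtained. We analyze the representative satisfying (4). By (P2), there is a known $s_0=n^C\tau$ such that:

- each accurate vertex has error at most $s_0$;
- each edge of $\Omega$ consisting of accurate vertices has $\rho_e(x)\le s_0$.

Call $e\in\Omega$ *accepted* if $\rho_e(x)\le s_0$. Repeatedly delete any vertex that lies in fewer than $D/2$ accepted edges among the remaining vertices. Let $U$ be the final set, and call the accepted edges inside $U$ *core edges*. Peeling arguments of this kind go back at least to Alon and Kahale [17].

**The core is large.** By (S1), at most $2\eta Dn$ edges are not accepted. By (S3), at most $\eta n$ vertices have degree below $0.9D$. So at most $21k\eta n$ vertices start with fewer than $0.8D$ accepted edges.

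Suppose that $s=\lceil42k\eta n\rceil$ vertices are deleted, and let $S$ be the first $s$ of them. At least half of them started with $0.8D$ or more accepted edges. Each of these lost at least $0.3D$ edges to earlier deletions. Thus at least $0.15Ds/k$ edges meet $S$ twice, contradicting (S2).

Hence $|V\setminus U|=O(\eta n)$. By (S1), the core edges form a $1-O(\eta)$ fraction of $\Omega$.

**Every core vertex has small error.** By (P2), any $q$ distinct edges through a vertex give an $n^C$-good block. Set $s_{i+1}=n^{C'}s_i$, for a sufficiently large constant $C'$, and define
$$B_i=\{v\in U:\|x_v-|a_v|\|>s_i\}.$$
These sets are nested, and $|B_0|\le\eta n$. Our bound on $\tau$ keeps $s_i$ small enough for Lemma 6 whenever $i\le\lceil\log_2n\rceil$.

By that lemma, a vertex $v\in B_{i+1}$ has fewer than $q$ core edges whose other vertices avoid $B_i$. So at least $D/4$ of its edges meet $B_i$ twice. By (S2),
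$$\frac{D}{4k}|B_{i+1}|\le\gamma D|B_i|,$$
and therefore $|B_{i+1}|\le|B_i|/2$. The set is empty after $\lceil\log_2n\rceil$ steps. Consequently
$$\|x_v-|a_v|\|\le n^{C\log n}\tau\qquad\text{for every }v\in U.\tag{7}$$

**Gaussian elimination.** By (7) and the gap bound in (P2), the minimizing sign vector $\sigma_e$ equals $\operatorname{sign}a_e$ on every core edge. For each $l$, solve
$$\prod_{v\in e}z_{v,l}=\sigma_{e,l}\quad\text{for all core edges }e,\qquad z_{v,l}\in\{\pm1\}.$$
This is a consistent linear system over $\mathbb F_2$.

Take any solution. Put $\zeta_v=z_{v,l}\operatorname{sign}(a_{v,l})$ on $U$, and $\zeta_v=1$ elsewhere. By (S1), $\prod_{v\in e}\zeta_v=1$ on a $1-O(\eta)$ fraction of $\mathcal E$. If $\mu_j$ is the mean of $\zeta$ on $V_j$, this says that $\prod_j\mu_j\ge1-O(\eta)$.

So the signs $\lambda_j=\operatorname{sign}\mu_j$ have product one, and the set
$$S=\bigcup_j\{v\in U\cap V_j:\zeta_v\ne\lambda_j\}$$
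has size $O(\eta n)$. Every core edge contains an even number of vertices of $S$. Thus at least $D|S|/(2k)$ edges meet $S$ twice, and (S2) forces $S=\emptyset$.

Set $b_v=z_v\circ x_v$ on $U$ and $b_v=0$ elsewhere. We have shown that, up to an equivalence whose scalings and inverse scalings are $\lesssim1$,
$$\|b_v-a_v\|\le n^{C\log n}\tau\quad(v\in U),\qquad|V\setminus U|=O(\eta n).\tag{8}$$

**Choosing a candidate.** Run Sections 5 and 6 on every configuration from Corollary 9. Discard any run in which a step is undefined. Each run takes polynomial time, because the number of rounds and the bit lengths are bounded in advance.

Return any $b$ that satisfies $|T^b_e-y_e|\le\tau'$ on all but an $\varepsilon/2$ fraction of $\Omega$, where $\tau'=n^{C\log n}\tau$. By (8), (P2) and (S1), the run from the accurate candidate passes this test. By (S1), any $b$ that passes satisfies $|T^b_e-T_e|\le\tau'+\tau$ on all but an $\varepsilon$ fraction of $\mathcal E$. This proves Theorem 2. ∎

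## 7. The exact threshold: proof of Theorem 1

Take $\varepsilon=1/2$, so that $D$ is constant. Put $m_-=\lceil0.9n\log n\rceil$ and $m_+=n\lceil2\log n\rceil$. W.h.p. $Dn\le m_-\le m_*\le m_+$, and the first $m_+$ edges are distinct. Let $\Omega_*$ be the first $m_*$ edges.

Once most rows are known, we solve for any row that has $r$ observations involving only known rows. The next lemma shows that this process reaches every vertex.

**Lemma 11.** W.h.p. the following holds for every $W_0\subseteq V$ with $|W_0|\le c_0n$. Define
$$W_{i+1}=\{v\in W_i:\text{fewer than }r\text{ edges }e\in\Omega_*\text{ have }e\cap W_i=\{v\}\}.$$
Then $W_i=\emptyset$ for some $i=O(\log n)$.

*Proof.* Call a vertex *light* if it lies in fewer than $0.01\log n$ of the first $m_-$ edges, and *heavy* otherwise. We claim that w.h.p. no two light vertices lie in one edge, or in two intersecting edges, among the first $m_+$.

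Fix distinct vertices $u,v$. A given sample contains both with probability at most $n^{-2}$. Two given samples contain $u$ and $v$ respectively, and intersect, with probability $O(n^{-3})$.

Condition on these one or two samples. Among the rest of the first $m_-$ samples, the number meeting $\{u,v\}$ is binomial with mean $(1.8-o(1))\log n$. By Chernoff's bound, it is below $0.02\log n$ with probability at most $n^{-1.6}$. The claim follows, because
$$(kn)^2\big(m_+n^{-2}+O(m_+^2n^{-3})\big)n^{-1.6}=o(1).$$

Apply (S2) to the first $m_+$ edges, with $\lceil2\log n\rceil\le3\log n$ in place of $D$. Each heavy vertex of $W_{i+1}$ lies in at least $0.005\log n$ edges that meet $W_i$ twice. So $W_{i+1}$ has at most $600k\gamma|W_i|=|W_i|/4$ heavy vertices.

Each light vertex of $W_{i+2}$ has at least $r$ edges in $\Omega_*$. One of these must contain another vertex of $W_{i+1}$. By the claim, that other vertex is heavy, and distinct light vertices give distinct heavy vertices. Hence $|W_{i+2}|\le|W_i|/2$. ∎

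We also need a perturbation bound. Suppose $r$ distinct edges pass through $v$, and all their other vertices satisfy $\|b_u-a_u\|\le s\le n^{-C}$. By (P2), the matrix with rows $b_{e\setminus v}$ has an inverse of norm at most $n^C$. Therefore
$$|T^b_e-T_e|\le s\text{ on these edges}\quad\Longrightarrow\quad\|b_v-a_v\|\le n^Cs.\tag{9}$$

**Part 1.** Before time $m_*$, some vertex $v$ has fewer than $r$ observed edges. Choose $h\ne0$ orthogonal to $a_{e\setminus v}$ for all those edges. Replacing $a_v$ by $a_v+\lambda h$ preserves every observed entry. By (P2), different values of $\lambda$ give different tensors.

**Part 2.** We prove a stable version. Let $b$ be any configuration with $|T^b_e-T_e|\le s$ on $\Omega_*$, where $0\le s\le n^{-C\log n}$.

By (S1) and Lemma 7, after an equivalence, $\|b_v-a_v\|\lesssim s$ outside a set $W_0$ of size at most $c_0n$. Apply (9) in each of the $O(\log n)$ rounds of Lemma 11. This bounds the error of every row, and gives
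$$\|T^b-T\|_\infty\le n^{C\log n}s.\tag{10}$$
Taking $s=0$ proves uniqueness.

**Part 3.** For each candidate, run Sections 5 and 6 to obtain $U$ and $b$. Declare the rows in $U$ known. In each subsequent round, consider every unknown vertex that has $r$ observed edges whose other vertices are known. Solve the resulting $r\times r$ linear system for its row, capping and rounding as in Step 4.

Discard a run if a system is singular or the process stalls. Return any completed $b$ with $|T^b_e-y_e|\le\tau''$ on all of $\Omega_*$, where $\tau''=n^{C\log n}\tau$ for a suitable $C$.

By (8), (9) and Lemma 11, the run from the accurate candidate finishes in $O(\log n)$ rounds and passes this test. By (10), with $s=\tau''+\tau$, every candidate that passes has the required accuracy. ∎

## 8. One-bit measurements: proof of Theorem 3

In this section, constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $k,r,K$. The configuration is $K'$-smooth for a constant $K'$, so (P3) holds. We choose a small $\delta$, then a large $\Theta$, then a small $\tau_0$, and finally a large $C_0$. Split the data into four batches, and let $m$ now denote the size of a batch.

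When $\xi=0$, integration over $\theta$ gives
$$\mathbb E[ry\mid e]=T_e,\qquad\mathbb E[r^2+2ry\theta\mid e]=T_e^2.\tag{11}$$
An error can change $y_i$ only if $|T_{e_i}-\theta_i|\le\tau_0$. W.h.p. each vertex lies in at most $2\tau_0m/n$ such samples per batch.

Let $\phi=O(1)$ be a function on $j$-links, chosen before a batch is read. For $p\in\{1,2\}$, that batch gives w.h.p. an estimate of
$$\mathbb E_f\big[T_{\{v\}\cup f}^{\,p}\,\phi(f)\big]\tag{12}$$
to within $\delta$, simultaneously for all $v\in V_j$. To see this, let $Y_i$ be the appropriate statistic from (11). Use the estimate $\frac nm\sum_{i:v\in e_i}Y_i\phi(e_i\setminus v)$, and apply Bernstein's inequality and a union bound.

We will construct a list of candidates of constant size. In the first three steps we analyze only the correct choices from each list.

**Batches 1 and 2: all magnitudes.** Apply Lemma 8 to the first batch, with $Z_i=r^2+2ry_i\theta_i$ and with $Z_i^0$ its error-free version. We obtain $\|\widehat M-M\|_F\le\delta n$, and a list containing $h$ with $\|h-\alpha_l\|\le\delta\sqrt n$.

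The rows of $Q_2$ are bounded, so the vector $g_l$ in (3) has $\|g_l\|_\infty=O(1)$. By convex programming we can therefore find $\hat g$ with
$$\|\hat g\|_\infty=O(1),\qquad\|\widehat M\hat g/n-h\|=O(\delta\sqrt n).$$

The vector $M\hat g/n-\alpha_l$ has norm $O(\delta\sqrt n)$ and has the form $Q_1w$. By (P3), $\|w\|=O(\delta)$. So all entries of this vector are $O(\delta)$.

The entries of $M\hat g/n$ are averages of the form (12), with $p=2$. Estimate them using the second batch, and do the same in every mode. Taking square roots gives $x$ with $\|x_v-|a_v|\|_1\le0.1$ for every vertex.

**Batch 3: signs where one component dominates.** Put
$$U_{j,l}=\Big\{v\in V_j:x_{v,l}\ge0.6,\ \sum_{l'\ne l}x_{v,l'}\le0.15\Big\}.$$
This set contains every $v\in V_j$ with $|a_{v,l}|\ge0.7$ and $\sum_{l'\ne l}|a_{v,l'}|\le0.05$. By the lower bound on the densities, it has size $\Omega(n)$ w.h.p. Its members satisfy
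$$|a_{v,l}|\ge\tfrac12,\qquad\sum_{l'\ne l}|a_{v,l'}|\le\tfrac14.\tag{13}$$

On the box $\prod_jU_{j,l}$ we therefore have $|T_e|\ge2^{-k}-4^{-k}$ and $\operatorname{sign}T_e=\operatorname{sign}a_{e,l}$. Take $\tau_0\le2^{-k-2}$. Then each sample in the box with $|\theta_i|\le2^{-k-2}$ gives a correct equation
$$y_i=\prod_{v\in e_i}\operatorname{sign}a_{v,l}.$$
The first half of batch 3 supplies $\Omega(C_0n\log n)$ such equations, at independent uniform positions in the box.

Consider another sign assignment, and let $\zeta$ be its ratio to the true one. Let $s$ be the sum over $j$ of the number of minority signs of $\zeta$ on $U_{j,l}$, and let $\mu_j$ be the mean of $\zeta$ there. The assignment violates a fraction
$$\frac{1-\prod_j\mu_j}2\ge\frac{1-\min_j|\mu_j|}2\ge\frac s{kn}$$
of the box. There are at most $2^k(kn)^s$ assignments with a given $s$. For large $C_0$, a union bound eliminates all those with $s\ge1$. So Gaussian elimination finds signs $z_{v,l}$ that equal $\operatorname{sign}a_{v,l}$, up to one common sign on each $U_{j,l}$.

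**The rest of batch 3: all rows.** For a $j$-link $f=(u_i)_{i\ne j}$, put
$$\phi_l(f)=\prod_{i\ne j}\frac n{|U_{i,l}|}\,z_{u_i,l}\,\mathbf 1[u_i\in U_{i,l}].$$
With $p=1$, the average (12) equals $(N_ja_v)_l$, where
$$(N_j)_{ll'}=\prod_{i\ne j}\frac1{|U_{i,l}|}\sum_{u\in U_{i,l}}z_{u,l}a_{u,l'}.$$
By (13),
$$|(N_j)_{ll}|\ge2^{1-k},\qquad\sum_{l'\ne l}|(N_j)_{ll'}|\le4^{1-k}.$$
Thus $N_j$ is diagonally dominant and $\|N_j^{-1}\|=O(1)$.

Use the second half of batch 3 to estimate every $N_ja_v$ to within $O(\delta)$. Enumerate a $\delta$-net for the $k$ matrices $N_j^{-1}$. Apply each choice to these estimates and clip the coordinates to $[-1,1]$. One resulting candidate has $\|b_v-a_v\|=O(\delta)$ for every $v$.

**Batch 4: selection.** Choose the candidate that minimizes $m^{-1}\sum_i(T^b_{e_i}-ry_i)^2$. Without errors, its expectation is $n^{-k}\|T^b-T\|_F^2$ plus a term independent of $b$. The errors change the empirical value by $O(\tau_0)$. The list has constant size, so Hoeffding's inequality shows that the selected candidate has mean squared error $O(\delta^2+\tau_0)+o(1)\le\varepsilon$. ∎

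## 9. Scope of the results

**Unknown thresholds.** In the one-bit model of [1], the thresholds are hidden. Only $\mathbb P(y=1\mid e)=\psi(T_e)$ is specified, for example with a logistic or probit link $\psi$. That model contains noisy $k$-XOR, even at rank one with uniform factors.

To see this, take a planted $k$-partite XOR instance with uniform hidden signs, in which each label is correct with probability $\psi(1)$. Assign independent uniform magnitudes in $[0,1]$ to its variables. This defines a rank-one tensor whose absolute values $|T_e|$ are known. Keep each label with probability
$$\frac{2\psi(|T_e|)-1}{2\psi(1)-1},$$
and otherwise replace it by a fair coin. The result has exactly the distribution of the one-bit model, and a sufficiently accurate estimate of $T$ predicts most parities.

So an analogue of Theorem 3 for these links would solve noisy $k$-XOR from nearly linearly many equations, which is believed to be hard. Our algorithms avoid this obstruction because they can identify equations that are certainly correct.

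**Remaining questions.** The rank and order are fixed throughout, and the dependence of the constants on $r$ is at least exponential. The proofs use the smoothness of the factors, so they do not cover all incoherent tensors. They also use the fact that a real number is determined by its magnitude and one bit. Whether $n\operatorname{poly}(r,\log n)$ samples suffice in polynomial time, and whether the theorems extend to complex factors, are not settled here.
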